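\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\Pc{\mathcal P}
\def\Ac{\mathcal A}
\def\Bc{\mathcal B}
\def\Ec{\mathcal E}
\def\Gc{\mathcal G}
\def\Lc{\mathcal L}
\def\Mc{\mathcal M}
\def\eps{\varepsilon}

\title[Mixing rates for the weakly damped NLS equation]{Exponential and almost exponential mixing for the weakly damped stochastic non-linear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract}:
We consider the cubic non-linear Schr\"odinger (NLS) equation on an interval, with an arbitrarily weak damping and an additive noise which is white in time. Debussche and Odasso proved polynomial mixing when sufficiently many modes are forced. We show that two modes are enough and that the rate is at least stretched exponential. If the noise has Gevrey regularity, for instance if it has finite rank, the rate is exponential in the defocusing case and at least $\exp(-t^{1-\eps})$, for any $\eps>0$, in the focusing case. In the latter case it is exponential as soon as a very sparse sequence of further modes is forced.

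\section*{Introduction}

The damped and randomly forced NLS equation is a basic model for dispersive waves whose losses are made up by a noisy source. We are interested in the long time behaviour of the one-dimensional cubic equation
\begin{equation}\label{intro}
\left\{
\begin{array}{l}
du+\alpha u\,dt-i\partial_x^2u\,dt-i\lambda|u|^2u\,dt=b\,dW,\qquad x\in(0,1),\\
u(t,0)=u(t,1)=0,\qquad u(0)=u_0 .
\end{array}\right.
\end{equation}
Here $\alpha>0$ is arbitrary, and $\lambda=1$ (focusing case) or $\lambda=-1$ (defocusing case).

Debussche and Odasso \cite{DO} treated $\lambda=1$ by a coupling method. They assumed that the first $N_0$ modes are forced, where $N_0$ depends on $\alpha$ and on the size of the noise, and obtained convergence to a unique stationary measure faster than any power of $t$. Polynomial mixing was later proved for other power nonlinearities \cite{GL}, on the whole space with large damping \cite{NS}, and on the line with weak damping \cite{NP}. Liu, Lu and Shi \cite{LLS} obtained it for the defocusing equation on tori of dimension at most three, with a saturating noise of finite rank.

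Exponential rates are known for the NLS equation with a bounded noise \cite{CXZZ}, \cite{CXZ}, and for the wave equation with a white noise of finite rank \cite{LL}. For the weakly damped NLS equation with white noise we know of no rate better than polynomial, and exponential mixing is recorded in \cite{NP} as open even on the torus.

The difficulty is the following. When the amplitude of the solution reaches a level $L$, two nearby trajectories may separate at the rate $L^2$. The energy estimates only bound the probability of this event by $e^{-cL}$ if $\lambda=1$, and by $e^{-cL^{3/2}}$ if $\lambda=-1$. They thus give no moment of the linearized flow, and a coupling which waits for the end of such excursions yields a stretched exponential rate.

In this article we keep control of the two trajectories during the excursions. If they have been coupled for a time $n$, their distance is of order $e^{-cn}$, so we can afford a shift of the noise which is $e^{o(n)}$ times larger than this distance. Two estimates exploit this remark. The first is a quantitative form of H\"ormander's theorem: two forced modes act on the first $N$ modes at the cost $e^{CN\log n}$. The second is a Foias-Prodi estimate which needs only $L^{1+\eps}$ modes. It is obtained from the second variation of a higher conservation law. The proof closes as long as $L\le n^{1-\eps}$. This gives the exponential rate for $\lambda=-1$, and misses it by an arbitrarily small power for $\lambda=1$.

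Several tools are borrowed. The Lyapunov functional comes from \cite{DO}, and our Foias-Prodi functional is a higher order version of the one used there. Higher conservation laws were used for the stochastic KdV equation in \cite{GMR}. The regularized inverse of the Malliavin matrix is taken from \cite{HM}, and its use in a coupling from \cite{KNS}, \cite{LL}. Stochastic Taylor expansions were applied to Malliavin matrices in \cite{KuSt}, and the Carbery-Wright inequality in \cite{NPS}. Our bound on the high frequencies is an almost conservation law in the spirit of \cite{ST}. Finally, the one-step coupling that we use for a general noise (Lemma \ref{unit}) adapts the compactness argument of \cite{CXZ}, \cite{LL}, \cite{LLS} and the quadratic variation argument of \cite{MP}.

Section 1 contains the notation and the main result, which is proved in section 2. The intermediate results stated there are established in sections 3 to 6.

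\section{Notation and Main result}

We regard $L^2=L^2(0,1;\mathbb C)$ as a real Hilbert space, with $(u,v)=\Re\int u\bar v$. We set $A=-\partial_x^2$ with Dirichlet conditions and $e_k=\sqrt2\sin k\pi x$. From now on $|\cdot|$ and $|\cdot|_p$ are the norms of $L^2$ and $L^p$, $\|\cdot\|_s=|A^{s/2}\cdot|$ and $\|\cdot\|=\|\cdot\|_1$. The projector onto the complex span $H_N$ of $e_1,\dots,e_N$ is $P_N$, and $Q_N=I-P_N$. Functions are identified with their odd $2$-periodic extensions.

The noise is diagonal, as in \cite{DO}:
$$
bW=\sum_{j\ge1}\sigma_jW_j,\qquad \sigma_{2k-1}=b_ke_k,\qquad \sigma_{2k}=ib_ke_k,
$$
where $b_k\in\R$ and the $W_j$ are independent real Brownian motions. Then \eqref{intro} reads
\begin{equation}\label{eq}
du=(-\alpha u+X(u))\,dt+b\,dW,\qquad X(u)=-iAu+i\lambda u^2\bar u .
\end{equation}
We always assume that, for some $\theta\in(0,\frac14]$,
\begin{equation}\tag{H}
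b_1b_2\ne0,\qquad \sum_k k^{2+2\theta}b_k^2<\infty .
\end{equation}
We will also use the Gevrey condition
\begin{equation}\tag{G}
\sup_k e^{k^\theta}|b_k|<\infty,
\end{equation}
and the following one: there are $\epsilon\in(0,1)$ and an increasing sequence of integers $(k_j)$ such that
\begin{equation}\tag{L}
k_{j+1}\le k_j^{1/\epsilon},\qquad |b_{k_j}|\ge\exp(-k_j^{1-\epsilon}).
\end{equation}
Any noise of finite rank satisfies (G). All three conditions hold if $b_k=e^{-\sqrt k}$ for $k=1$ and $k=2^{2^j}$, $j\geq 0$, and $b_k=0$ otherwise.

The Lyapunov functional is
$$
V(u)=1+\tfrac12\|u\|^2-\tfrac\lambda4|u|_4^4+c_0|u|^6 .
$$
If $\lambda=-1$ we take $c_0=0$ and set $q=\frac12$. If $\lambda=1$ we set $q=\frac13$ and choose $c_0$, by the Gagliardo-Nirenberg inequality, so that $|u|_4^4\le\frac14\|u\|^2+\frac{c_0}2|u|^6$. In both cases
\begin{equation}\label{V}
V\ge1+\tfrac14\|u\|^2+\tfrac14|u|_4^4+\tfrac{c_0}2|u|^6,\qquad DV(u)u\ge V-1,\qquad |u|_\infty^3\le CV .
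\end{equation}

Equation \eqref{eq} is globally well posed in $H^1_0$ (see \cite{dBD}, \cite{DO}). The mild solution is constructed pathwise, and is a locally Lipschitz function of $u_0$ and of the stochastic convolution. We denote by $(\Pc_t)$ the associated Feller semi-group. For probability measures on $H^1_0$, $\|\mu-\nu\|_W$ is the supremum of $\int f\,d(\mu-\nu)$ over the functions $f$ with $\sup|f|+\mathrm{Lip}(f)\le1$.

\begin{Theorem}\label{main}
Let $\alpha>0$, $\lambda=\pm1$, and assume {\rm(H)}. Then $(\Pc_t)$ has a unique stationary probability measure $\nu$ on $H^1_0$, and $\int e^{\eta V^q}d\nu<\infty$ for some $\eta>0$. Moreover, there exist $C,c>0$ such that, for any probability measure $\mu$ on $H_0^1$ and any $t\ge0$,
\begin{equation}\label{rate}
\|\Pc_t^*\mu-\nu\|_W\le Ce^{-ct^\beta}\Big(1+\int\|u\|^2d\mu(u)\Big),
\end{equation}
where $\beta>0$ can be chosen as follows.
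\begin{itemize}
\item[(a)] Assume {\rm(G)}. If $\lambda=-1$, then $\beta=1$. If $\lambda=1$, then any $\beta<1$ is allowed, and $\beta=1$ is allowed when {\rm(L)} also holds.
\item[(b)] If $\inf_k k^{a}|b_k|>0$ for some $a$, then $\beta=1$ for both signs.
\item[(c)] Under {\rm(H)} alone, any $\beta<\frac12$ is allowed if $\lambda=1$, and any $\beta<\frac34$ if $\lambda=-1$.
\end{itemize}
\end{Theorem}

\begin{Remark}
Case (c) already contains Theorem 1.1 of \cite{DO}, with $N_0=2$, a rougher noise and a faster rate. Our method cannot reach $N_0=1$: if only $e_1$ is forced, the functions which are symmetric about $x=\frac12$ form an invariant subspace.
\end{Remark}

\begin{Remark}
We do not prove \eqref{rate} with $\beta=1$ for the focusing equation with a noise of finite rank. One would have to handle amplitudes $L$ of order $n$, and our bound on the cost of acting on $L$ modes is then no longer $e^{o(n)}$.
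\end{Remark}

Below, $n$ is a large integer which plays the role of a time scale. The constants $C,c>0$ may depend on $\alpha$, $b$ and on the exponents that have been fixed, but never on $n$.

\section{Proof of Theorem \ref{main}}

We couple two solutions $u,u'$ on successive intervals $[n,2n]$, so that the bound on their distance is squared on each interval. We first state the estimates that are needed, then a sufficient condition for mixing, and finally we construct the coupling.

\subsection{A priori estimates}
The next three results are proved in section 4. We set $\Bc=\{V\le2\}$.

\begin{Proposition}\label{energy}
For any $p>0$, $\E V(u(t))^p\le e^{-p\alpha t/4}V(u_0)^p+C_p$. There exists $\eta>0$ such that, for $u_0\in\Bc$ and $\rho>0$,
\begin{equation}\label{sup}
\sup_t\E e^{\eta V(u(t))^q}\le C,\qquad \P\Big(\sup_{[0,2n]}V(u)^q\ge\rho\Big)\le Cne^{-\eta\rho}.
\end{equation}
If $u_0\in\Bc$ and $p\ge q$ then, outside an event of probability $C\exp(-cn^{q/p})$,
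\begin{equation}\label{average}
\int_0^{2n}V(u(t))^pdt+\sum_{j=1}^{2n}V(u(j))^p\le Cn .
\end{equation}
\end{Proposition}

Although the equation has no smoothing effect, the high modes are eventually small.

\begin{Proposition}\label{tail}
Let $g(z)=\log(1+z)$ or, if {\rm(G)} holds, $g(z)=z$. There exists $0<\gamma\le\alpha\wedge1$ such that, for $u_0\in\Bc$ and outside an event of probability $Ce^{-cn}$,
$$
\|Q_Nu(t)\|\le2n^{3/2}\big(e^{-\gamma n}+e^{-g(n^{-12}N^\theta)}\big),\qquad t\in[n/2,2n],\quad N\ge1 .
$$
\end{Proposition}

We fix $\kappa=\gamma/5$ once and for all. Under (G), we take an integer $s\ge1$ and a number $L\in[n^{2/3},n]$, and we set
$$
M=3\lceil n^{13/\theta}\rceil,\qquad \delta=4n^{3/2}e^{-\gamma n},
$$
$$
\Gc=\big\{u\;:\;V(u)\le L^3,\quad\|Q_{M/3}u\|\le\delta,\quad\|P_Mu\|_{2s+1}\le C_*L^{2s+3/2}\big\}.
$$

\begin{Proposition}\label{regular}
Assume {\rm(G)}. There exists $C_*$ such that, for $u_0\in\Bc$, the solution stays in $\Gc$ during $[n,2n]$ outside an event of probability $C\exp(-c(n\wedge L^{3q}))$.
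\end{Proposition}

In $\Gc$, the dynamics is exponentially close to the Galerkin system on $H_M$ with drift
$$
F(x)=-\alpha x+P_MX(x).
$$
Indeed, $X$ maps $H_{M/3}$ into $H_M$. So if $u$ satisfies the first two conditions defining $\Gc$ and $x=P_Mu$, then
\begin{equation}\label{galerkin}
|P_MX(u)-P_MX(x)|+|Q_MX(x)|\le n^C\delta .
\end{equation}

\subsection{The Foias-Prodi estimates}
We use the conservation laws of Zakharov and Shabat (see \cite{FT}, Part I, Chapter I). Set $w_1=u$ and $w_{j+1}=-i\partial_xw_j-\frac\lambda2\bar u\sum_{k=1}^{j-1}w_kw_{j-k}$. Then $E_s(u)=\frac12\Re\int_{-1}^1\bar uw_{2s+1}dx$ is conserved by the equation $\partial_tu=X(u)$ on the circle, that is
\begin{equation}\label{conserved}
DE_s(u)X(u)=0\qquad\text{for smooth }u .
\end{equation}
Give the weight $j+1$ to $\partial_x^ju$ and to $\partial_x^j\bar u$. By the recursion, $E_s=\|u\|_s^2+R_s$, where $R_s$ is a combination of integrals of monomials of weight $2s+2$ with at least four factors. Such a monomial carries at most $2s-2$ derivatives. Integrating by parts, we may assume that each factor carries at most $s-1$.

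For $x,v\in H_M$ we define a symmetric operator $B(x)$ on $H_M$ by
$$
J(x,v)=(B(x)v,v)=\tfrac12D^2E_s(x)(v,v)+C_1L^{2s}|v|^2 .
$$
If $x$ solves the Galerkin system and $v$ solves its linearization with the feedback $-\Lambda P_NB(x)v$, the drift of $J$ is
$$
\Lc J=D_xJ\,F(x)+\tfrac12\sum_{j\le2M}D_x^2J(\sigma_j,\sigma_j)+2\big(B(x)v,\,DF(x)v-\Lambda P_NB(x)v\big).
$$

\begin{Proposition}\label{FP}
Assume {\rm(G)}. There exist $C_1,C_2$ such that the following holds with $N=\lceil C_2L^{1+1/s}\rceil$ and $\Lambda=C_2L^{2s+2}$. If $u,u'\in\Gc$, $x=P_Mu$ and $v=P_M(u'-u)$, then $I\le B(x)\le n^CI$ and
$$
\Lc J(x,v)\le-\tfrac32\alpha J(x,v)+n^C\delta .
$$
\end{Proposition}

Without (G) we use a cruder fact: the term which makes the $L^2$ distance grow is non-resonant at high frequencies.

\begin{Lemma}\label{osc}
Let $I$ be an interval of length at most $1$. Let $z\in C(I;Q_NL^2)$ satisfy $|z|+|\partial_tz+iAz|\le Z$ on $I$, and let $f\in C(I;H^{3/4}(\R/2\mathbb Z))$. Then
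$$
\Big|\int_I(f\bar z,z)\,dt\Big|\le CZ^2\Big(\frac1N\sup_I|f|_{H^{3/4}}+\sup_{|t-t'|\le1/N}|f(t)-f(t')|_{H^{3/4}}\Big).
$$
\end{Lemma}

We only use this lemma, and prove it, for even $f$. Both proofs are in section 5.

\subsection{Hypoelliptic estimates}
Let $\tilde F(x)=\chi(|x|^2/n^4)F(x)$, where $\chi$ is smooth, compactly supported and equal to $1$ on $[0,4]$. Then $\tilde F$ and its derivatives up to order three are bounded by $n^C$, and $P_M\Gc\subset\{|x|\le n^2\}$. For $x\in H_M$ we solve
\begin{equation}\label{ode}
y_t=x+\int_0^t\tilde F(y_{t'})\,dt'+P_MbW(t),\qquad 0\le t\le\tau=n^{-\omega},
\end{equation}
and we set $\Phi(x,W)=y_\tau$ and $\Gamma_t=D_xy_t$. Here $\omega$ is a large integer. \emph{The constants $C$ do not depend on $\omega$}. We fix $\omega$ large with respect to them, and then take $n$ large. In particular $\Gamma_t^{\pm1}$ is $n^C$-Lipschitz in $t$, and the second derivatives of $\Phi$ with respect to $x$ and to the path $P_MbW$ are bounded by $1$.

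\begin{Proposition}\label{hypo}
There are integers $1\le m(N)\le CN$, with $m(N)\le CN^{1-\epsilon^2/2}$ under {\rm(L)}, which have the following property. Let $N\le M$, $m(N)\le n$, $|x|\le n^2$ and $K=2\tau^{-48m(N)}$. Then, with probability at least $1-\tau$,
\begin{equation}\label{obs}
|P_N\phi|\le\tau^{1/2}|\phi|+K\Big(\int_0^\tau\sum_{j\le4}(\phi,\Gamma_t^{-1}\sigma_j)^2dt\Big)^{1/2}\qquad\text{for all }\phi\in H_M .
\end{equation}
\end{Proposition}

For the full equation we only need a qualitative statement.

\begin{Proposition}\label{dense}
Let $u$ solve \eqref{eq}, and let now $\Gamma_t$ be the linearized flow along $u$, which is invertible on $L^2$. Almost surely, the operator $h\mapsto\int_0^1\sum_{j\le4}h_j(t)\Gamma_t^{-1}\sigma_j\,dt$ from $L^2(0,1;\R^4)$ to $L^2$ has dense range.
\end{Proposition}

These two results are proved in section 6.

\subsection{Couplings and a sufficient condition for mixing}
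Suppose that the law of a shifted path $W+\int h$ is at total variation distance $\eps$ from the law of $W$. By maximal coupling, there is a Wiener process $W'$, on an extension of the probability space, such that $\P(W'\ne W+\int h)=\eps$. The construction is measurable with respect to parameters (see \cite{KS}, section 1.2). We call $(W,W')$ the \emph{coupling associated with $h$}. The shift need not be adapted.

\begin{Lemma}\label{shift}
Let $\Ec$ be a $d$-dimensional space of $\R^4$-valued step functions, with the $L^2$ norm, acting by shifts on $W_1,\dots,W_4$. Let $h$ be a measurable $\Ec$-valued function of $W$ such that $|h|\le\eps$ and $|h(W+\int k)-h(W)|\le\eps|k|$ for $k\in\Ec$. Then the associated coupling satisfies $\P(W'\ne W+\int h)\le Cd\eps$.
\end{Lemma}

\begin{proof}
We may assume $d\eps\le\frac12$. Write $W=\int\xi+W^\perp$, where $\xi$ is a standard Gaussian vector of $\Ec$, with density $p$, independent of $W^\perp$. For fixed $W^\perp$, the map $T(\xi)=\xi+h$ is a bi-Lipschitz bijection. The distance between the laws of $\xi$ and $T(\xi)$ is therefore $\frac12\int|p(T\xi)\det DT(\xi)-p(\xi)|\,d\xi$. The result follows from $|\det DT-1|\le Cd\eps$ and $|p(T\xi)/p(\xi)-1|\le e^{\eps|\xi|+\eps^2}-1$.
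\end{proof}

All our couplings are built on consecutive intervals. On each of them, conditionally on the joint past, both noises are Wiener processes. Hence $u$ and $u'$ each have the law of a solution, and the a priori estimates apply to both.

We set $r=u'-u$. We say that \emph{the stage $[n,2n]$ succeeds} if
$$
|r(t)|\le e^{-\kappa n/3}\ \text{ for all integers }t\in[n,2n],\qquad\text{and}\qquad|r(2n)|\le e^{-2\kappa n}.
$$

\begin{Theorem}\label{criterion}
Let $\beta\in(0,1]$. Assume that for any large $n$ there is a coupling on $[n,2n]$, depending measurably on $(u(n),u'(n))$, such that
\begin{equation}\label{stage}
\P\big(|r(n)|\le e^{-\kappa n}\text{ and the stage }[n,2n]\text{ fails}\big)\le Ce^{-cn^\beta}
\end{equation}
whenever $u_0,u_0'\in\Bc$, whatever the coupling used on $[0,n]$. Then the conclusions of Theorem \ref{main} hold with this $\beta$.
\end{Theorem}

The proof is given in section 3.

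\subsection{Construction of the coupling}
We verify \eqref{stage} in the three cases of Theorem \ref{main}.

\medskip
\noindent\textbf{Case a.} We may assume $\beta\ge\frac23$. We choose the parameters as follows:
\begin{itemize}
\item if $\lambda=-1$, then $L=n^{2/3}$ and $s=3$;
\item if $\lambda=1$ and $\beta<1$, then $L=n^\beta$ and $\beta(1+\frac1s)<1$;
\item if $\lambda=1$, $\beta=1$ and (L) holds, then $L=n$ and $(1+\frac1s)(1-\frac{\epsilon^2}2)<1$.
\end{itemize}
Let $N$ be given by Proposition \ref{FP}. In each case $L^{3q}=n^\beta$ and $m(N)\le n^{1-c}$, so that
\begin{equation}\label{K}
K=e^{o(n)} .
\end{equation}

\underline{Step 1:} an interval of length $\tau$.

Consider two states $u,u'\in\Gc$, set $x=P_Mu$ and $v=P_M(u'-u)$, and assume $|v|\le e^{-\kappa n/2}$. Let $\Ec$ be the space of $\R^4$-valued step functions on $[0,\tau]$ with $K^2$ equal steps. With $\Gamma$ given by \eqref{ode}, we define
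$$
\Ac:\Ec\to H_M,\qquad\Ac h=\int_0^\tau\sum_{j\le4}h_j(t)\Gamma_t^{-1}\sigma_j\,dt .
$$
We imitate the feedback of Proposition \ref{FP} by taking
$$
\xi=\tau\Lambda P_NB(x)v,\qquad\eps=\tau K^{-2},\qquad\phi=(\eps+\Ac\Ac^*)^{-1}\xi,\qquad h=-\Ac^*\phi .
$$
The operator $\Ac$ is bounded by $1$ and is $1$-Lipschitz with respect to shifts in $\Ec$. Thus $h$ and its Lipschitz constant are bounded by $K^C|v|$. We use the coupling associated with $h$. By Lemma \ref{shift} and \eqref{K},
\begin{equation}\label{tv}
\P\Big(W'\ne W+\int h\Big)\le K^Ce^{-\kappa n/2}\le e^{-\kappa n/3}.
\end{equation}

The error made on the feedback is $\varrho=\xi+\Ac h=\eps\phi$. It always satisfies $|\varrho|\le|\xi|\le n^C\tau|v|$. The vector $\Ac^*\phi$ is the projection onto $\Ec$ of the function $t\mapsto((\phi,\Gamma_t^{-1}\sigma_j))_{j\le4}$, which is $n^C|\phi|$-Lipschitz. It therefore differs from this function by at most $K^{-2}|\phi|$ in $L^2$. Since $\xi\in H_N$, on the event \eqref{obs} we have
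$$
\eps|\phi|^2+|\Ac^*\phi|^2=(\xi,P_N\phi)\le|\xi|\big(2\tau^{1/2}|\phi|+K|\Ac^*\phi|\big)\le3K|\xi|\big(\eps|\phi|^2+|\Ac^*\phi|^2\big)^{1/2},
$$
and so $|\varrho|\le3\tau^{1/2}|\xi|$. Proposition \ref{hypo} then gives
\begin{equation}\label{residual}
\E|\varrho|\le4\tau^{1/2}|\xi|\le n^C\tau^{3/2}|v| .
\end{equation}

Set $x_+=\Phi(x,W)$ and $v_+=\Phi(x+v,W+\int h)-x_+$. By Taylor's formula and \eqref{K},
$$
v_+=\Gamma_\tau(v+\Ac h)+O(|v|^2+|h|^2)=\Gamma_\tau(v-\xi+\varrho)+O(\tau^2|v|).
$$
Let $w=P_MbW$ and $\Omega_0=\{\sup_{[0,\tau]}|w|\le\tau^{2/5}\}$. This event is invariant under $w\mapsto-w$, and $\P(\Omega_0^c)\le C\exp(-c\tau^{-1/5})\le e^{-n}$. On $\Omega_0$,
\begin{align*}
x_+-x&=w(\tau)+\tau F(x)+O(n^C\tau^{7/5}),\\
v_+-v&=\tau\big(DF(x)v-\Lambda P_NB(x)v\big)+\varrho+O(n^C\tau^{7/5}|v|).
\end{align*}
The derivatives of $B$ are bounded by $n^C$ near $x$. In particular $B(x_+)\ge0$ on $\Omega_0$. We expand $J$ to second order in $x$ and to first order in $v$. The term which is linear in $w(\tau)$ has mean zero on $\Omega_0$. By \eqref{residual}, Proposition \ref{FP} and $|v|^2\le J$,
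\begin{equation}\label{onestep}
\E\big(J(x_+,v_+)1_{\Omega_0}\big)\le J+\tau\Lc J+n^C\tau^{6/5}|v|^2\le(1-\alpha\tau)J(x,v)+n^C\delta .
\end{equation}

\underline{Step 2:} the interval $[n,2n]$.

Let $t_l=n+l\tau$, $x_l=P_Mu(t_l)$ and $v_l=P_Mr(t_l)$. On $[t_l,t_{l+1}]$ we use the coupling of Step 1 if its assumptions hold at time $t_l$. Otherwise we use the same noise for both solutions. Let $G_l$ be the event on which
\begin{itemize}
\item $|r(n)|\le e^{-\kappa n}$, and both solutions stay in $\Gc$ during $[n,t_l]$;
\item for each $k<l$, we have $|v_k|\le e^{-\kappa n/2}$, and both $\Omega_0$ and $W'=W+\int h$ hold for the increments on $[t_k,t_{k+1}]$.
\end{itemize}
On $G_{l+1}$, by \eqref{galerkin} and Gronwall's lemma, $(x_{l+1},v_{l+1})$ is within $n^C\delta$ of the pair $(x_+,v_+)$ built from $(x_l,v_l)$. Set $a_l=\E(J(x_l,v_l)1_{G_l})$. Since $J(x_+,v_+)\ge0$ on $\Omega_0$, \eqref{onestep} gives $a_{l+1}\le(1-\alpha\tau)a_l+n^C\delta$. Hence
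$$
a_l\le n^{C+\omega}\big(e^{-2\kappa n-\alpha l\tau}+e^{-5\kappa n}\big).
$$
By Chebyshev's inequality, and since $\alpha\ge5\kappa$, each of the events
$$
G_l\cap\{|v_l|>e^{-\kappa n/2}\},\qquad G_{n/\tau}\cap\{|v_{n/\tau}|>\tfrac12e^{-2\kappa n}\}
$$
has probability at most $n^{C+\omega}e^{-\kappa n}$. There are only $n^{\omega+1}$ steps. Thus, by \eqref{tv} and Proposition \ref{regular}, outside an event of probability $Ce^{-cn^\beta}$ the inequality $|r(n)|\le e^{-\kappa n}$ implies $G_{n/\tau}$ and $|v_{n/\tau}|\le\frac12e^{-2\kappa n}$. The stage then succeeds, because $|Q_Mr|\le2\delta$. This proves \eqref{stage}.

\medskip
\noindent\textbf{Case b.} Here we act on the first $N$ modes directly, $N$ being a power of $n$ chosen below. Let $\tilde u$ start from $u'(n)$ at time $n$ and be driven by $W+\int h$, where
$$
bh=-i\lambda P_N\big(\tilde u^2\bar{\tilde u}-u^2\bar u\big)1_{t<T}.
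$$
The time $T\le 2n$ is the first one at which $V(u)\vee V(\tilde u)\ge n^3$ or $|\tilde u-u|\ge e^{-\kappa n/2}$, and $T=2n$ if there is none. The shift is adapted and $|h|\le CN^an^2e^{-\kappa n/2}$. By Girsanov's theorem and Pinsker's inequality, the associated coupling satisfies $u'=\tilde u$ outside an event of probability $Ce^{-cn}$.

We discard a further event of probability $Ce^{-cn}$, using \eqref{sup} and Fernique's theorem. We may then assume that $V(u)\vee V(u')<n^3$, and that $bW$ and $bW'$ are $\frac13$-H\"older in $L^2$ with constant $n$ on each unit interval. By the equation, $u$ and $u'$ are $\frac13$-H\"older in $H^{-1}$ with constant $n^C$. By interpolation, $f=i\lambda uu'$ is bounded and $\frac1{24}$-H\"older in $H^{3/4}$, with constants $n^C$.

Let $r_0=|r(n)|\le e^{-\kappa n}$. Up to time $T$, we have $|P_Nr(t)|\le e^{-\alpha(t-n)}r_0$, and $z=e^{\alpha(t-n)}Q_Nr$ solves
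$$
\partial_tz+iAz=e^{\alpha(t-n)}Q_N\big(i\lambda(u\bar u+u'\bar u')r+f\bar r\big).
$$
Hence $\frac d{dt}|z|^2=2(f\bar z,z)+O(n^2r_0|z|)$. By Lemma \ref{osc}, $Z=\sup_{[n,T]}|z|$ satisfies
$$
Z^2\le r_0^2+Cn^3r_0Z+n^CN^{-1/24}(Z+r_0)^2,
$$
with $C$ independent of $N$. We take for $N$ a large power of $n$ and obtain $|r(t)|\le Cn^3e^{-\kappa n-\alpha(t-n)}$ on $[n,T]$. So $T=2n$ and the stage succeeds. This is \eqref{stage} with $\beta=1$.

\medskip
\noindent\textbf{Case c.} Set $Y=\int_0^1(V(u)+V(u'))^{2/3}dt\ge1$. If the two solutions have the same noise, \eqref{V} and Gronwall's lemma give
\begin{equation}\label{growth}
|r(1)|\le e^{CY}|r(0)| .
\end{equation}

\begin{Lemma}\label{unit}
For any $R,\vartheta>0$ there exist $\eps_0,C_0>0$ with the following property. If $V(u_0)\vee V(u_0')\le R$ and $|r(0)|\le\eps_0$, there is a coupling on $[0,1]$ such that
\begin{itemize}
\item[(i)] $|r(1)|\le e^{-\alpha/2}|r(0)|$ with probability at least $1-\vartheta$;
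\item[(ii)] \eqref{growth} holds with probability at least $1-C_0|r(0)|$, with $C$ independent of $R$ and $\vartheta$.
\end{itemize}
\end{Lemma}

\begin{proof}
We begin with a pathwise remark. Let $\sup_{[0,1]}\|u\|\le R'$, and let $\tilde u$ start from $u_0'$ and be driven by $W+\int h$. As long as $|\tilde u-u|_\infty\le1$, Gronwall's lemma bounds $\|\tilde u\|$ by a constant $C'=C'(R,R')$, and $|\tilde u-u|$ by $C'(|r(0)|+|h|)$. So if $|r(0)|+|h|$ is small, interpolation gives $|\tilde u-u|_\infty\le C'(|r(0)|+|h|)^{1/2}$ on all of $[0,1]$. With $\Ac$ the operator of Proposition \ref{dense}, it follows that
\begin{equation}\label{lin}
\big|\tilde u(1)-u(1)-\Gamma_1(r(0)+\Ac h)\big|\le C'(|r(0)|+|h|)^{3/2}.
\end{equation}

Next, let $v_k\to0$ weakly in $L^2$, with $|v_k|\le1$, and set $z_k=e^{\alpha t}\Gamma_tv_k$. Then $\frac d{dt}|z_k|^2=2(i\lambda u^2\bar z_k,z_k)$, and $P_Nz_k(t)\to0$ for all $N$ and $t$. We apply Lemma \ref{osc} to $Q_Nz_k$ and let $k$, then $N$, tend to infinity. We find $\limsup|\Gamma_1v_k|\le e^{-\alpha}$.

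By Proposition \ref{dense}, the self-adjoint contractions $S_\eps=\eps(\eps+\Ac\Ac^*)^{-1}$ tend strongly to $0$. Therefore $S_\eps v_\eps\to0$ weakly for any unit vectors $v_\eps$, and $\limsup_{\eps\to0}\|\Gamma_1S_\eps\|_{\Lc(L^2)}\le e^{-\alpha}$ almost surely. Since $\Ac$ is Hilbert-Schmidt, it is the norm limit of its restrictions $\Ac_d$ to step functions with $2^d$ equal steps. So we can choose $\eps$ and $d$ such that $S=\eps(\eps+\Ac_d\Ac_d^*)^{-1}$ satisfies
$$
\P\big(\|\Gamma_1S\|_{\Lc(L^2)}<e^{-2\alpha/3}\big)>1-\vartheta/3 .
$$
The set $\{V\le R\}$ is compact in $L^2$. By the pathwise remark, $\Gamma_1$ and $\Ac_d$ are almost surely norm continuous at $u_0$ on this set. By Fatou's lemma the same pair $(\eps,d)$ is suitable near $u_0$, so finitely many pairs are enough.

Choose $R'$ such that $\P(\sup_{[0,1]}\|u\|>R'/2)\le\vartheta/3$ whenever $V(u_0)\le R$. Let $\chi\in[0,1]$ be a Lipschitz function of $\sup_{[0,1]}\|u\|$, equal to $1$ below $R'/2$ and to $0$ above $R'$ (or if the solution does not exist on $[0,1]$). We use the coupling associated with
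$$
h=-\chi\,\Ac_d^*(\eps+\Ac_d\Ac_d^*)^{-1}r(0).
$$
Thanks to the cut-off, Lemma \ref{shift} applies and $\P(u'\ne\tilde u)\le C_0|r(0)|$. Moreover $r(0)+\Ac h=(1-\chi)r(0)+\chi Sr(0)$. If $\eps_0$ is small, (i) follows from \eqref{lin}. When $\chi>0$, \eqref{lin} also gives $|\tilde u(1)-u(1)|\le(\|\Gamma_1\|_{\Lc(L^2)}+1)|r(0)|$, and $\|\Gamma_1\|_{\Lc(L^2)}\le\exp\int_0^1|u|_\infty^2dt$. When $\chi=0$, we have $h=0$. This proves (ii).
\end{proof}

Write $\beta=q/p$ with $p>\frac23$. On $[j,j+1]\subset[n,2n]$ we use Lemma \ref{unit} if $V(u(j))\vee V(u'(j))\le R$ and $|r(j)|\le e^{-\kappa n/2}$. Otherwise we use the same noise. Call $j$ \emph{bad} if $V(u(j))\vee V(u'(j))>R$, or if the lemma is used and (i) fails. Let $Y_j$ be the analogue of $Y$ on $[j,j+1]$.

By \eqref{average} and Azuma's inequality, the following holds outside an event of probability $Ce^{-cn^\beta}$: (ii) never fails, there are at most $(2\vartheta+CR^{-p})n$ bad indices, and $\sum Y_j^{3p/2}\le Cn$. H\"older's inequality then gives
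$$
\sum_{j\text{ bad}}\Big(CY_j+\frac\alpha2\Big)\le Cn(\vartheta+R^{-p})^{1-\frac2{3p}}\le\frac{\kappa n}2,
$$
for a suitable choice of $R$ and $\vartheta$, on which these constants $C$ do not depend. If $|r(n)|\le e^{-\kappa n}$, we obtain by induction $|r(j)|\le e^{-\kappa n/2-\alpha(j-n)/2}$ for $n\le j\le2n$. The stage succeeds, and \eqref{stage} holds.

\subsection{Conclusion}
In each case \eqref{stage} holds with the announced value of $\beta$. Theorem \ref{main} now follows from Theorem \ref{criterion}.

\section{Proof of Theorem \ref{criterion}}

\subsection{One attempt at coupling}
Fix $n_0$ so large that the right hand sides of \eqref{stage} for $n=2^jn_0$, $j\ge0$, add up to at most $\frac14$. By continuity with respect to the initial data, there is a ball $\Bc_0\subset\Bc$ of $H^1_0$, centred at $0$, with the following property: two solutions which start in $\Bc_0$ and have the same noise satisfy $|r(n_0)|\le e^{-\kappa n_0}$ with probability at least $\frac34$.

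For $u_0,u_0'\in\Bc_0$ we use the same noise on $[0,n_0]$, and then run the stages $[2^jn_0,2^{j+1}n_0]$. We set $\zeta=n_0$ if $|r(n_0)|>e^{-\kappa n_0}$. Otherwise $\zeta$ is the end of the first stage which fails, and $\zeta=\infty$ if none fails. Then
\begin{equation}\label{zeta}
\P(\zeta<\infty)\le\tfrac12,\qquad\P(t\le\zeta<\infty)\le Ce^{-ct^\beta}.
\end{equation}
Let $t$ be an integer in a stage $[n,2n]$. On $\{\zeta=\infty\}$ we have
$$
\|r(t)\|\le\pi Ne^{-\kappa n/3}+\|Q_Nu(t)\|+\|Q_Nu'(t)\|.
$$
We take $N=\lceil e^{\kappa n/6}\rceil$ and apply Proposition \ref{tail} with $g(z)=\log(1+z)$. Together with \eqref{zeta}, this gives
\begin{equation}\label{close}
\E\big((1\wedge\|r(t)\|)1_{\zeta>t}\big)\le Ce^{-ct^\beta},\qquad t\in\mathbb N .
\end{equation}

\subsection{Return to the small ball}
Without noise, $V-1$ decays at least like $e^{-\alpha t}$, by \eqref{V}. The stochastic convolution is a centred Gaussian variable in $C([0,t];H^1_0)$, so it is arbitrarily small with positive probability. Hence, for any $R$, two solutions which start in $\{V\le R\}$ and have the same noise are both in $\Bc_0$ at some fixed integer time, with a probability which is bounded below.

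Let $T$ be the first integer time at which both are in $\Bc_0$. By the first inequality of Proposition \ref{energy} and the classical Foster-Lyapunov argument (\cite{MT}, Chapter 15), there exists $c_1>0$ such that, for all initial data,
\begin{equation}\label{return}
\E e^{c_1T}\le U(u_0,u_0'):=C\big(V(u_0)+V(u_0')\big).
\end{equation}

\subsection{Conclusion}
Let $d_t(u_0,u_0')$ be the supremum of $\Pc_tf(u_0)-\Pc_tf(u_0')$ over the functions $f$ which are $1$-Lipschitz for the distance $1\wedge\|\cdot\|$. For a small $\eps>0$ and $t\in\mathbb N$, set
$$
\Theta(t)=1+\max_{k=0,\dots,t}\ \sup_{\Bc_0\times\Bc_0}e^{\eps k^\beta}d_k<\infty .
$$
The function $t^\beta$ is subadditive. So the Markov property at time $T$, \eqref{return} and Jensen's inequality give, for all initial data,
\begin{equation}\label{dt}
e^{\eps t^\beta}d_t(u_0,u_0')\le\Theta(t)\,\E e^{\eps T}\le\Theta(t)\,U(u_0,u_0')^{\eps/c_1}.
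\end{equation}
For data in $\Bc_0$ we use \eqref{close} on $\{\zeta>t\}$, and \eqref{dt} from time $\zeta$ on $\{\zeta\le t\}$. We obtain
$$
e^{\eps t^\beta}d_t\le C+\Theta(t)\,\E(\Xi^\eps1_{\zeta<\infty}),\qquad\Xi=e^{\zeta^\beta}U(u(\zeta),u'(\zeta))^{1/c_1}.
$$
We sum over the values of $\zeta$, using \eqref{zeta}, the Cauchy-Schwarz inequality and Proposition \ref{energy}. This shows that $\E(\Xi^{\eps_1}1_{\zeta<\infty})\le C$ for some $\eps_1>0$. By H\"older's inequality,
$$
\E(\Xi^\eps1_{\zeta<\infty})\le C^{\eps/\eps_1}2^{-1+\eps/\eps_1}\le\tfrac34
$$
if $\eps$ is small. Thus $\Theta(t)\le C+\frac34\Theta(t)$, and $\Theta$ is bounded. Taking also $\eps\le c_1/3$, we infer from \eqref{dt} that
$$
d_t(u_0,u_0')\le Ce^{-\eps t^\beta}\big(V(u_0)^{1/3}+V(u_0')^{1/3}\big).
$$
This extends to real $t$ by the semi-group property and Proposition \ref{energy}.

It follows that $(\Pc_t^*\delta_0)$ is a Cauchy family for the complete metric $\|\cdot\|_W$. Its limit $\nu$ is stationary by the Feller property, and has the stated moment by \eqref{sup} and Fatou's lemma. We integrate the last inequality with respect to $\nu(du_0')$. Since $V^{1/3}\le C(1+\|u\|^2)$, we obtain \eqref{rate} for Dirac masses, and then for all $\mu$. Uniqueness follows by dominated convergence.

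\section{Proof of the a priori estimates}

As in \cite{dBD} and \cite{DO}, the use of It\^o's formula for $V$ is justified by approximation.

\medskip
\noindent\textbf{Proof of Proposition \ref{energy}.}
The mass and the Hamiltonian are conserved by $X$. Moreover, by \eqref{V},
$$
\sum_j|D^2V(\sigma_j,\sigma_j)|\le CV^{2/3},\qquad\sum_j(DV\sigma_j)^2\le C\big(\|u\|^2+|u|_3^6+c_0|u|^{10}\big)\le CV^{2-q}.
$$
These constants depend on $b$ only through a bound on $\sum k^2b_k^2$. Hence
\begin{equation}\label{ito}
dV\le\big(C-\tfrac34\alpha V\big)dt+d\Mc,\qquad d\langle\Mc\rangle\le CV^{2-q}dt .
\end{equation}
In the rest of this proof we only use \eqref{ito} with $\frac12\alpha$ in place of $\frac34\alpha$. For $p>0$ it gives
\begin{equation}\label{itop}
dV^p\le\big(C_p-\tfrac14p\alpha V^p\big)dt+d\Mc_p,\qquad d\langle\Mc_p\rangle\le C_pV^{2p-q}dt,
\end{equation}
and the first assertion follows. For $p=q$ the quadratic variation is of the same order as the dissipation. So for small $\eta$ the drift of $e^{\eta V^q}$ is at most $C-e^{\eta V^q}$. Integration and optional stopping give \eqref{sup}.

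Let $p\ge q$ and $\beta=q/p$. By \eqref{sup} we may assume that $V^p\le n$ on $[0,2n]$. Then $d\langle\Mc_p\rangle\le Cn^{1-\beta}V^pdt$. We use the exponential martingale inequality
$$
\P\Big(\sup\big(\Mc_p-\tfrac\eps2\langle\Mc_p\rangle\big)\ge n\Big)\le e^{-\eps n}
$$
with $\eps=cn^{\beta-1}$. For small $c$ the bracket is absorbed by the dissipation in \eqref{itop}, and we obtain the bound on the integral in \eqref{average}. For the sum we write
$$
V(u(j))^p\le\int_{j-1}^j(V^p+C_p)\,dt+\int_{j-1}^j(t-j+1)\,d\Mc_p,
$$
and apply the same inequality to the martingale $\int(t-\lfloor t\rfloor)\,d\Mc_p$.

\medskip
\noindent\textbf{Proof of Proposition \ref{tail}.}
Set $\psi_t(k)=g(n^{-12}|k|^\theta)\wedge2\gamma t$. Let $I_t$ be the bounded Fourier multiplier $e^{\psi_t(k)}$, and let $z=I_tu$. Then $z(0)=u_0$ and
$$
dz=\big(-\alpha z+X(z)+2\gamma\Pi_tz+\mathcal R\big)dt+I_tb\,dW,\qquad\mathcal R=i\lambda\big(I_t(u^2\bar u)-z^2\bar z\big),
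$$
where $\Pi_t$ is one of the projectors $Q_N$. By (H) or (G), $\sum k^2e^{2\psi_t(k)}b_k^2\le C$. The $Q_N$ are uniformly bounded on $L^4$ by the theorem of M. Riesz, so that $DV(z)\Pi_tz\le CV(z)$.

The function $\psi_t$ is even and subadditive. Thus, if $k=k_1+k_2+k_3$ and $|k_1|\ge|k_2|\ge|k_3|$,
$$
0\le\psi_t(k_1)+\psi_t(k_2)+\psi_t(k_3)-\psi_t(k)\le2\psi_t(k_2)+2\psi_t(k_3)\le4n^{-12}|k_2|^\theta .
$$
Since $|k|\le3|k_1|$ and $\sum|k|^\theta|\hat z(k)|\le C\|z\|$, Young's inequality gives $\|\mathcal R\|\le Cn^{-12}\|z\|^3$. Hence $DV(z)\mathcal R\le Cn^{-12}V(z)^4$.

If $\gamma$ is small, $V(z)$ therefore satisfies \eqref{ito}, with $\frac12\alpha$, until it reaches $n^3$. By the proof of \eqref{sup}, this happens before time $2n$ with probability at most $Ce^{-cn}$. Otherwise $\|I_tu(t)\|\le2n^{3/2}$ on $[0,2n]$, which implies the result.

\medskip
\noindent\textbf{Proof of Proposition \ref{regular}.}
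Let $T$ be the first time after $n/2$ at which one of the first two conditions defining $\Gc$ fails. By \eqref{sup} and Proposition \ref{tail}, $\P(T<2n)\le C\exp(-c(n\wedge L^{3q}))$. We work on $[n/2,T)$ and set
$$
x=P_Mu,\qquad S=2s+1,\qquad\ell=L\vee\|x\|_S^{1/(S+1/2)} .
$$
We have $\|x\|^2+|x|_4^4+|x|_\infty^3\le CL^3$. Interpolation between $H^1$ and $H^S$ gives
\begin{equation}\label{GN}
|\partial_x^jx|_p\le C(L/\ell)^c\,\ell^{j+1-1/p},\qquad0\le j\le S-1,\quad p\in\{4,\infty\}.
\end{equation}
In each monomial of $R_S$ we estimate four factors in $L^4$ and the others in $L^\infty$. This yields
$$
|R_S(x)|+|DR_S(x)x|\le C(L/\ell)^c\ell^{2S+1}\le\tfrac14\|x\|_S^2+CL^{2S+1}.
$$
So for a large constant $C'$, the quantity $Y=E_S(x)+C'L^{2S+1}$ is comparable to $\ell^{2S+1}$, and $DE_S(x)x\ge Y-CL^{2S+1}$. If one factor of a monomial is replaced by $\sigma_j$, three others can still be estimated in $L^4$. Thus
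$$
|DE_S(x)\sigma_j|\le C\|\sigma_j\|_S\,\ell^{-3/4}Y,\qquad|D^2E_S(x)(\sigma_j,\sigma_j)|\le C\|\sigma_j\|_S^2\,\ell^{-1}Y .
$$
By \eqref{conserved} and \eqref{galerkin}, the contribution of $X$ to $dY$ is $O(n^C\delta)dt$. Since $\ell^{3/2}\ge n$, It\^o's formula gives
$$
dY\le\big(CL^{2S+1}-\tfrac34\alpha Y\big)dt+d\Mc,\qquad d\langle\Mc\rangle\le Cn^{-1}Y^2dt .
$$
Let $Z=(Y/C''L^{2S+1})^k$, where $k=cn$, $c$ is small and $C''$ is large. The drift of $Z$ is at most
$$
k\big(\tfrac\alpha4Z^{1-1/k}-\tfrac\alpha2Z\big)\le\tfrac14k\alpha(1-Z).
$$
At time $n/2$ we have $Z\le n^{Ck}$, because $M$ is a power of $n$. Therefore $\E(Z(n)1_{T>n})\le1+n^{Ck}e^{-k\alpha n/8}\le2$. By optional stopping, $Z$ reaches $2^k$ during $[n,2n\wedge T]$ with probability at most $(2+k\alpha n)2^{-k}$. Otherwise $Y\le2C''L^{2S+1}$ on this interval, which gives the third condition.

\section{Proof of the Foias-Prodi estimates}

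\noindent\textbf{Proof of Proposition \ref{FP}.}
By \eqref{GN} and the definition of $\Gc$, $|\partial_x^jx|_\infty\le CL^{j+1}$ for $j\le2s$. Hence a differential polynomial in $x,\bar x$ of weight $k\le2s+1$ is bounded by $CL^k$.

\underline{Step 1:} coercivity. Set $B=B(x)$ and $B_0=A^s+C_1L^{2s}$. Integrating by parts in $D^2R_s$, we find
$$
(B-B_0)z=P_M\sum_{j\le2s-2}\big(a_j\partial_x^jz+a_j'\partial_x^j\bar z\big),\qquad z\in H_M,
$$
where $a_j$ and $a_j'$ have weight $2s-j$. Therefore
$$
|(B-B_0)z|\le C\sum_{j\le2s-2}L^{2s-j}\|z\|_j\le CC_1^{-1/s}|B_0z|,
$$
with $C$ independent of $C_1\geq 1$. By (G), the same bound holds for the operator
$$
B_1=-\alpha DB(x)x+\tfrac12\sum_{j\le2M}D^2B(x)(\sigma_j,\sigma_j).
$$
If $T$ is symmetric and $\|TB_0^{-1}\|\le\eps$, then $-\eps B_0\le T\le\eps B_0$, because $B_0^{-1/2}TB_0^{-1/2}$ is symmetric and similar to $TB_0^{-1}$. We can thus fix $C_1$ such that
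$$
\|BB_0^{-1}-I\|\le\tfrac12,\qquad\tfrac12B_0\le B\le2B_0,\qquad B_1\le\tfrac\alpha4B .
$$
In particular $I\le B\le n^CI$. Taking adjoints in the first inequality, we get $|v|\le2|B_0^{-1}Bv|$. Since $B_0^{-1}\le2B^{-1}$, it follows that
\begin{equation}\label{poincare}
|v|^2\le4|P_NBv|^2+4N^{-2s}(B_0^{-1}Bv,Bv)\le4|P_NBv|^2+8N^{-2s}J .
\end{equation}

\underline{Step 2:} the drift. By definition,
\begin{align*}
\Lc J={}&-2\alpha J+(B_1v,v)-2\Lambda|P_NBv|^2+2C_1L^{2s}(v,DX(x)v)\\
&+\tfrac12D^3E_s(x)\big(P_MX(x),v,v\big)+D^2E_s(x)\big(v,P_MDX(x)v\big).
\end{align*}
Both $x$ and $v$ are within $2\delta$ of $H_{M/3}$, and all the arguments lie in $H_{3M}$. So removing $P_M$ in the second line costs at most $n^C\delta$. We now differentiate \eqref{conserved} twice in the direction $v$:
$$
D^3E_s(x)(X(x),v,v)+2D^2E_s(x)(v,DX(x)v)=-DE_s(x)\,D^2X(x)(v,v).
$$
No derivative of $v$ is left on the right. The $L^2$ gradient of $E_s$ has weight $2s+1$, and $|D^2X(x)(v,v)|_1\le CL|v|^2$. Also $|(v,DX(x)v)|\le CL^2|v|^2$. Hence
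$$
\Lc J\le-\tfrac74\alpha J-2\Lambda|P_NBv|^2+CL^{2s+2}|v|^2+n^C\delta .
$$
We insert \eqref{poincare} and take $C_2$ large. This ends the proof.

\medskip
\noindent\textbf{Proof of Lemma \ref{osc}.}
Cut $I$ into $N$ intervals of equal length. On such an interval $[t_0,t_1]$, replace $f(t)$ by $f(t_0)$, and $z(t)$ by $e^{-i(t-t_0)A}z(t_0)$. The second change is at most $Z/N$ in $L^2$, so the total error is within the claimed bound. What remains on $[t_0,t_1]$ is at most
$$
C\sum_{|k|,|l|>N}|\hat f(t_0,k+l)|\,|\hat z(t_0,k)|\,|\hat z(t_0,l)|\,\Big|\int_{t_0}^{t_1}e^{i\pi^2(k^2+l^2)t}dt\Big|\le CN^{-2}Z^2\sum_k|\hat f(t_0,k)| .
$$
The last sum is bounded by $C|f(t_0)|_{H^{3/4}}$, and we add the $N$ contributions.

\section{Proof of the hypoelliptic estimates}

Both proofs rest on one identity. Let $\sigma=\sigma_{2l-1}=b_le_l$ and $\zeta\in\mathbb C$, and set $\zeta'=i\lambda b_l^2(2\zeta+\bar\zeta)$. With $e_0=0$ and $e_{-k}=-e_k$, we have
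\begin{equation}\label{bracket}
D^3X(\sigma,\sigma,\zeta e_k)=2\zeta'e_l^2e_k=\zeta'(2e_k-e_{k+2l}-e_{k-2l}).
\end{equation}
If $b_l\ne0$, the map $\zeta\mapsto\zeta'$ is bijective and $|\zeta|\le b_l^{-2}|\zeta'|$.

\medskip
\noindent\textbf{Proof of Proposition \ref{hypo}.}
The process $\phi_t=(\Gamma_t^{-1})^*\phi$ solves $\dot\phi_t=-D\tilde F(y_t)^*\phi_t$. So $(y_t,\phi_t)$ is a diffusion. On $\{|y|\le2n^2\}$ its diffusion fields and its generator are
$$
Z_j=\sigma_j\cdot\nabla_y\quad(1\le j\le2M),\qquad Z_0=F(y)\cdot\nabla_y-DF(y)^*\phi\cdot\nabla_\phi+\tfrac12\sum_{j\ge1}Z_j^2 .
$$
For a word $w$ of length $|w|$ in the letters $0,\dots,2M$, we denote by $Z_w$ the corresponding product. For $p\in H_M$ we set $f_p(y,\phi)=(\phi,p)$.

\underline{Step 1:} the length of the words.

We have $Z_0f_p=-(\phi,DF(y)p)$. So \eqref{bracket} gives, for $k+2l\le M$,
$$
f_{\zeta'e_{k+2l}}=Z_{2l-1}^2Z_0f_{\zeta e_k}+2f_{\zeta'e_k}-f_{\zeta'e_{k-2l}} .
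$$
We use this with $l=1$, starting from $k=1$ and $k=2$. We find an integer $m=m(N)\le CN$ with the following property.
\begin{itemize}
\item[$(*)$] For $k\le N$, the functions $f_{e_k}$ and $f_{ie_k}$ are linear combinations of the $Z_wf_{\sigma_j}$, $|w|\le m$, $j\le4$, and the moduli of the coefficients add up to at most $e^m$.
\end{itemize}
Under (L) and for large $N$, let $l$ be the largest $k_j$ below $N^{1/2}$, so that $l\ge N^{\epsilon/2}$. We first reach all $k\le2l$ as above. We then make at most $N/l$ jumps of size $2l$. Each jump adds three letters and multiplies the sum of the coefficients by at most $C\exp(2l^{1-\epsilon})$. So $(*)$ holds with $m\le Cl+CNl^{-\epsilon}\le CN^{1-\epsilon^2/2}$.

\underline{Step 2:} one direction and one short interval.

Set $\Delta=\tau^2$ and $R=12m\le12n$. We claim that, if $|y_0|\le n^2+2$, $|\phi_0|\le2$ and $|P_N\phi_0|\ge\tau$, then
\begin{equation}\label{trial}
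\P\Big(\int_0^\Delta\sum_{j\le4}(\phi_t,\sigma_j)^2dt\ge\Delta^{4R}\Big)\ge\frac12 .
\end{equation}
One coordinate of $P_N\phi_0$ has modulus at least $\tau/\sqrt{2N}\ge\Delta$. By $(*)$, there are a function $f=f_{\sigma_j}$, $j\le4$, and a word $w_0$ with $|w_0|\le m$, such that the numbers $c_w=Z_wf(y_0,\phi_0)$ satisfy
$$
|c_{w_0}|\ge e^{-m}\Delta\ge\Delta^{2m}.
$$
As long as $|y|\le2n^2$, iteration of It\^o's formula gives
$$
f(y_t,\phi_t)=T(t)+\mathrm{Rem}(t),\qquad T(t)=\sum_{|w|<R}c_wI_w(t).
$$
Here the $I_w$ are the iterated It\^o integrals, the letter $0$ standing for $dt$. The remainder is a sum of $(2M+1)^R$ iterated integrals of order $R$, whose innermost integrands are the $Z_wf$ with $|w|=R$.

We first bound the remainder. Write polynomials in $(y,\phi)$ in the $4M$ real coordinates. Each $Z_j$ raises the degree $d$ by at most two, and multiplies the sum of the moduli of the coefficients by at most $n^Cd^2$. So $|Z_wf|\le n^{CR}$ for $|w|=R$, $|y|\le2n^2$ and $|\phi|\le3$. The process stays in this region during $[0,\Delta]$ with probability at least $\frac78$. Each integration multiplies the supremum in time of the $L^2(\Omega)$ norm by at most $\Delta^{1/2}$. After stopping at the exit time, Chebyshev's inequality gives
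\begin{equation}\label{rem}
\P\big(|f(y_t,\phi_t)-T(t)|\le n^{CR}\Delta^{R/2}\big)\ge\tfrac34\qquad\text{for each }t\le\Delta .
\end{equation}

We now bound $T$ from below. Let $w$ consist of the non-zero letters $j_1,\dots,j_k$, preceded, separated and followed by blocks of $a_0,\dots,a_k$ zeros. With $t_0=0$ and $t_{k+1}=t$,
$$
I_w(t)=\int_{0<t_1<\dots<t_k<t}\ \prod_{l=0}^k\frac{(t_{l+1}-t_l)^{a_l}}{a_l!}\ dW_{j_1}(t_1)\cdots dW_{j_k}(t_k).
$$
Integrals with different sequences $(j_1,\dots,j_k)$ are orthogonal. We keep only the words which have the same sequence as $w_0$, and set $P(z)=\sum c_w\prod_lz_l^{a_l}/a_l!$, the sum being over these words. By It\^o's isometry,
$$
\int_0^\Delta\E T(t)^2dt\ge\int_{z_l\ge0,\ \sum z_l\le\Delta}P(z)^2dz\ge\int_{[0,\Delta/R]^{k+1}}P(z)^2dz .
$$
The coefficients of a polynomial of degree at most $R$ in at most $R$ variables are bounded by $C^R$ times its $L^2$ norm on the unit cube. Indeed, its expansion in orthonormal products of Legendre polynomials has at most $4^R$ terms, and each of these products has coefficients at most $C^R$. We rescale the cube and use $\sum a_l+\frac{k+1}2\le m+\frac12$ for the word $w_0$. This gives
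$$
\Big(\int_0^\Delta\E T(t)^2dt\Big)^{1/2}\ge\frac{C^{-R}}{m!}\Big(\frac\Delta R\Big)^{m+1/2}|c_{w_0}| .
$$
Hence there is a deterministic $t\le\Delta$ such that $\|T(t)\|_{L^2(\Omega)}\ge n^{-CR}\Delta^{3m}=n^{-CR}\Delta^{R/4}$.

The Carbery-Wright inequality (\cite{CW}, Theorem 8) states that a non-zero polynomial $T$ of degree at most $R$ in a Gaussian vector satisfies
$$
\P\big(|T|\le\eps\|T\|_{L^2(\Omega)}\big)\le CR\,\eps^{1/R},
$$
with an absolute constant $C$. By approximation in $L^2$, it extends to sums of Wiener chaoses of order at most $R$, and so to $T(t)$. Thus $|T(t)|\ge n^{-CR}\Delta^{R/4}$ with probability at least $\frac34$.

Since $\omega$ is large, we deduce from \eqref{rem} that $|(\phi_t,\sigma_j)|\ge\Delta^R$ with probability at least $\frac12$. This function of $t$ has Lipschitz constant at most $n^C\le\Delta^{-1}$, and \eqref{trial} follows.

\underline{Step 3:} all directions at once.

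Let $O(\phi)$ be the square root of the integral in \eqref{obs}. It is a seminorm, and $O(\phi)\le|\phi|$. Note that $2/K=\Delta^{2R}$. The set
$$
\Sigma=\{\phi\in H_M:\ |\phi|=1,\ |P_N\phi|\ge\tau^{1/2}\}
$$
contains a $\frac1K$-net with at most $(3K)^{2M}$ points. For $\phi\in\Sigma$ and $t\le\tau$ we have $|\phi_t-\phi|\le n^C\tau$, so that $|\phi_t|\le2$ and $|P_N\phi_t|\ge\tau$. On the event $\Omega_1=\{\sup_{[0,\tau]}|bW|\le1\}$ we also have $|y_t|\le n^2+2$.

We apply \eqref{trial} and the Markov property on the $1/\tau$ consecutive intervals of length $\Delta$. We obtain $\P(\Omega_1\cap\{O(\phi)<2/K\})\le2^{-1/\tau}$ for each $\phi$ in the net. Therefore $O\ge1/K$ on all of $\Sigma$, outside an event of probability at most
$$
(3K)^{2M}2^{-1/\tau}+\P(\Omega_1^c)\le\exp\big(\omega n^C-n^\omega\log2\big)+C\tau^2\le\tau .
$$
This gives \eqref{obs} on $\Sigma$. For the other unit vectors, \eqref{obs} is obvious.

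\medskip
\noindent\textbf{Proof of Proposition \ref{dense}.}
Set $w=bW$, and denote by $\Delta$ the increments along the dyadic partitions of $[0,1]$, whose mesh is $\eps$. Almost surely, the following holds. The path $w$ is $\frac13$-H\"older in $H^1_0$. The covariations of $W_j$ and $W_k$ along these partitions converge to $t1_{j=k}$. For each $N$, $\sum|Q_N\Delta w|^2$ converges to $\sum_{j>2N}|\sigma_j|^2$. By approximation, for any continuous function $a:[0,1]\to L^2$ we then have
\begin{equation}\label{qv}
\sum(a(t),\Delta w)^2\longrightarrow\int_0^1\sum_j(a(t),\sigma_j)^2dt .
\end{equation}
We fix such a path.

Let $\phi$ be orthogonal to the range, and let $\phi_t=(\Gamma_t^{-1})^*\phi$. Then $\phi_t$ is orthogonal to $H_2$ for all $t$. The function $\phi_t$ is continuous in $L^2$ and $C^1$ in $H^{-2}$. The function $y=u-w$ is continuous in $H^1$ and $C^1$ in $H^{-1}$. By interpolation, $\|\Delta\phi\|_{-1}+|\Delta y|=o(\eps^{1/2})$ uniformly.

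Let $G:H^1_0\to H^1_0$ be a polynomial in $u,\bar u$ with smooth coefficients. It follows that
$$
\Delta(\phi_t,G(u(t)))=(\phi_t,DG(u(t))\Delta w)+o(\eps^{1/2})
$$
uniformly. So if $(\phi_t,G(u(t)))$ vanishes identically, \eqref{qv} shows that $(\phi_t,DG(u(t))\sigma_1)$ does too.

Suppose that $(\phi_t,p)=0$ for all $t$, where $p=\zeta e_k$. Differentiation in time gives $(\phi_t,DX(u(t))p)=0$. Two applications of the preceding remark give $(\phi_t,D^3X(\sigma_1,\sigma_1,p))=0$. By \eqref{bracket} with $l=1$ and induction, $\phi$ is orthogonal to every $H_N$. Hence $\phi=0$.

\end{document}
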